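# Counterexamples to Nussbaum's attractor conjecture and to the coincidence problem for commuting maps of a ball

Claude

*Autonomous unpublished manuscript*

**Abstract.** The closed unit ball of every infinite-dimensional Banach space has a continuous self-map with a compact attractor for compact sets and no periodic point. This disproves a conjecture of Nussbaum. We also construct commuting real-analytic self-maps of the three-dimensional ball that agree at no point, and polynomial ones in dimension four. These pairs have a common iterate, and we prove that no such pair exists on the disk.

## 1. Introduction

All maps are continuous, and $B^n$ is the closed Euclidean unit ball.

### Attractors

Let $T:C\to C$ be a map. A nonempty compact set $M\subset C$ with $T(M)\subset M$ is an *attractor for compact sets* if, for every compact $K\subset C$ and every neighbourhood $U$ of $M$, we have $T^n(K)\subset U$ for all large $n$. The following conjecture goes back to Nussbaum [14]; see also [11, 12].

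> **Attractor conjecture.** If $C$ is a closed bounded convex subset of a Banach space and $T:C\to C$ has an attractor for compact sets, then $T$ has a fixed point.

The known results are positive and need extra hypotheses:

- compactness or set-contraction conditions (Browder [3], Nussbaum [14], Hale and Lopes; see [8]);
- equicontinuity of the iterates (Janos and Solomon [11]);
- conditions that make a fixed point index available (Mallet-Paret and Nussbaum [12]);
- compactness of some iterate (Cauty [4]).

We show that the conjecture is false, even with "periodic point" in place of "fixed point".

**Theorem 1.** Let $C$ be an infinite-dimensional Banach space or its closed unit ball. There is a map $T:C\to C$ that has an attractor for compact sets and no periodic point.

### Commuting maps of a ball

Must two commuting maps $F,G:B^n\to B^n$ have a *coincidence*, that is, a point with $F(x)=G(x)$? See [13, 16] for this problem. The answer is yes if one map is a homeomorphism of $B^n$, by Brouwer's theorem, and if $n=1$ (Horn [9]).

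Horn conjectured a positive answer for all compact convex sets. Temur [15] recently gave an infinite-dimensional counterexample. To my knowledge, no finite-dimensional counterexample was known.

**Theorem 2.** Suppose that $m>1$ is not a prime power, for example $m=6$. For every $n\ge3$ there are real-analytic maps $F,G:\mathbb R^n\to\mathbb R^n$ that send $B^n$ into its interior and satisfy
$$FG=GF,\qquad F^m=G^m,\qquad F(x)\ne G(x)\quad\text{for all }x\in B^n.$$
For $n\ge4$ they can be chosen polynomial. For $n\ge8$ they can be chosen to be polynomial automorphisms of $\mathbb R^n$.

Consequently, every convex set of dimension at least three in a Banach space has two commuting self-maps without a coincidence.

Neither $n\ge3$ nor the condition on $m$ can be relaxed.

**Theorem 3.** Let $F,G:B^n\to B^n$ commute and satisfy $F^m=G^m$, where $m\ge1$. If $n\le2$, or if $m$ is a prime power, then $F$ and $G$ have a coincidence.

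The coincidence problem for balls is thus decided in every dimension except two. On the disk we settle only the case $F^m=G^m$.

### Method and credit

Temur starts from an exactly commuting, coincidence-free ladder $f_kg_{k+1}=g_kf_{k+1}$ of tree maps, due to Oversteegen and Rogers. He extends the maps over convex sets without enlarging their images, which preserves the identities. He then assembles the levels in a weighted product and applies a shift.

We apply this idea to a ladder whose levels are all the same pair $(f,hf)$ on $S^3$. Here $h$ is a periodic rotation and $f$ is a version of the equivariant degree-zero map of Conner and Floyd [5]. For Theorem 1 we form the weighted product and let a shift act on paths in it. For Theorem 2 one level suffices.

## 2. The ladder

Let $p,q>1$ be coprime and put $m=pq$. On $S^3\subset\mathbb C^2$ define
$$g_1(z,w)=(e^{2\pi i/p}z,w),\qquad g_2(z,w)=(z,e^{2\pi i/q}w),\qquad h=g_1g_2.$$
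The group $\Gamma=\langle g_1,g_2\rangle$ is cyclic of order $m$, generated by $h$. If neither $p$ nor $q$ divides $k$, then $h^k$ has no fixed point on $S^3$.

Conner and Floyd constructed equivariant maps of degree zero. We need the following refinement, which is standard obstruction theory.

**Lemma 4.** There is a $\Gamma$-equivariant map $f:S^3\to S^3$ that is not surjective.

*Proof.* Subdivide the two coordinate circles at the $p$-th and $q$-th roots of unity, respectively. Give $S^3=S^1*S^1$ the join cell structure. The 3-cells form one free orbit, represented by a tetrahedron $e$. The 2-cells form two free orbits, with oriented representatives $\sigma_1,\sigma_2$ such that
$$\partial e=(1-g_1)\sigma_1+(1-g_2)\sigma_2.$$
Let $Y$ be the 2-skeleton and put $N=\sum_{g\in\Gamma}g$. The fundamental cycle of $S^3$ is $Ne$. Since $Y$ is simply connected, the Hurewicz theorem and the homology sequence of $(S^3,Y)$ give
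$$\pi_2(Y)=H_2(Y)\cong\mathbb Z[\Gamma]/(N),$$
with $[\partial e]$ corresponding to $1$.

Choose positive integers $a,b$ with
$$a\equiv1,\ b\equiv0\pmod p,\qquad a\equiv0,\ b\equiv1\pmod q.$$
Let $f_0$ be the join of the circle maps $z\mapsto z^a$ and $w\mapsto w^b$. It is cellular and equivariant, and its degree $ab$ is divisible by $m$.

On cellular chains write $f_0(e)=re$, with $r\in\mathbb Z[\Gamma]$. Since $Nr=abN$, the augmentation of $r$ is $ab$. Hence $r-(ab/m)N$ lies in the augmentation ideal, which is generated by $1-g_1$ and $1-g_2$. Therefore
$$(f_0)_*[\partial e]=(1-g_1)\alpha_1+(1-g_2)\alpha_2$$
for some $\alpha_1,\alpha_2\in H_2(Y)$.

For $j=1,2$, alter $f_0|Y$ in the interior of $\sigma_j$ by adding a sphere representing $-\alpha_j$. Make the corresponding change on every translate of $\sigma_j$. The orbits are free, so this gives an equivariant map $f:Y\to Y$, and $f_*[\partial e]=0$.

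Thus $f|\partial e$ extends to a map $e\to Y$. Extending equivariantly over the other 3-cells gives $f:S^3\to Y$. ∎

## 3. Proof of Theorem 1

We first construct a compact set $Z$ with an isometry $h$ that has no periodic point. A point of our convex set will encode a path approaching $Z$. The map $T$ will apply $h$ and advance a short way along that path.

### Step 1. The weighted product

For each $i\ge2$, apply Lemma 4 with $(p,q)=(i,i+1)$, obtaining $h_i$ and $f_i$. The map $f_i$ is null-homotopic, so it extends to $F_i:B^4\to S^3$. Put
$$B=\prod_{i\ge2}B^4,\qquad F=\prod_{i\ge2}F_i:B\to B,\qquad Q=\prod_{k\ge0}B.$$
Regard $Q$ as a compact convex subset of the Hilbert space $\mathcal H$ with norm
$$|x|^2=\sum_{k\ge0}\sum_{i\ge2}4^{-k-i}|x_{k,i}|^2.$$
Then $0\in Q$ and $|x|\le1/3$ on $Q$. Let $h$ be the linear isometry acting by $h_i$ on each coordinate $x_{k,i}$. It preserves $Q$. Define
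$$Q_n=\{x\in Q:x_k=F(x_{k+1})\text{ for }k<n\},\qquad Z=\bigcap_nQ_n.$$

The set $Z$ is nonempty and compact. Its points have all coordinates $x_{k,i}$ in $S^3$, where $F_i$ commutes with $h_i$. Hence $hZ=Z$. Moreover, **$h$ has no periodic point in $Z$**, because $h_i^j$ has no fixed point on $S^3$ when $0<j<i$.

Write $d(x)=\operatorname{dist}(x,Z)$. This function is $h$-invariant, and $\max_{Q_n}d\to0$ by compactness.

**Lemma 5.** There are a map $c:Q\times(0,1]\to Q$ and a nondecreasing function $\omega:(0,1]\to(0,1]$, with $\omega(s)\ge s$ and $\omega(s)\to0$ as $s\to0$, such that
$$c(x,s)=x\ \text{ if }d(x)\le s,\qquad d(c(x,s))\le\omega(s)\ \text{ for all }x,s.$$

*Proof.* The formula
$$\rho_n(x)=(F^nx_n,\dots,Fx_n,x_n,x_{n+1},\dots)$$
defines a retraction $Q\to Q_n$. Interpolate by
$$\rho_{n+\theta}(x)=\rho_n\big((1-\theta)x+\theta\rho_{n+1}(x)\big),\qquad0\le\theta\le1.$$
This gives a continuous family $(\rho_u)_{u\ge0}$ with $\rho_0=\mathrm{id}$, $\rho_u|Z=\mathrm{id}$ and $\rho_u(Q)\subset Q_{\lfloor u\rfloor}$. Set
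$$c(x,s)=\rho_{u(x,s)}(x),\qquad u(x,s)=\max\{0,\ d(x)/s-1\}.$$
Then $c(x,s)=x$ when $d(x)\le s$.

We claim that $\sup_xd(c(x,s))\to0$ as $s\to0$. By compactness, it suffices to consider sequences $s_j\to0$ and $x_j\to x$ for which $u(x_j,s_j)$ converges in $[0,\infty]$. If the limit is infinite, use $\max_{Q_n}d\to0$. If it is finite, then $d(x_j)\to0$, so $x\in Z$ and $c(x_j,s_j)\to x$. This proves the claim.

Take $\omega(s)$ to be the larger of $s$ and $\sup\{d(c(x,s')):x\in Q,\ 0<s'\le s\}$. ∎

### Step 2. The convex set

Let $\Lambda$ consist of those $\lambda\in C_0[0,\infty)$ such that $0\le\lambda\le1$, the function $\lambda$ is nonincreasing, and $e^t\lambda(t)$ is nondecreasing. It is closed, bounded and convex in the supremum norm.

For $u\in C_0[0,\infty)$ with $0\le u\le1$, define
$$\widehat u(t)=\sup_{r\ge0}u(r)e^{-\max\{0,t-r\}}.$$
For each $r$, the function of $t$ under the supremum is 1-Lipschitz and belongs to $\Lambda$. Also $\widehat u(t)\le\max\{e^{-t/2},\sup_{r\ge t/2}u(r)\}$. Hence $\widehat u\in\Lambda$. The definition gives
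$$\widehat u\ge u,\qquad \widehat u(0)=\|u\|,\qquad \|\widehat u-\widehat v\|\le\|u-v\|,\qquad \widehat u=u\ \text{ for }u\in\Lambda.\tag{1}$$

Let $\mathcal P$ be the set of all paths $[0,\infty)\to Q$. It is a closed bounded convex subset of the separable Banach space of paths $\eta$ in $\mathcal H$ with $e^{-t}\eta(t)\to0$, normed by $\|\eta\|=\sup_te^{-t}|\eta(t)|$. Convergence in $\mathcal P$ is locally uniform convergence.

Using the maximum norm on the product, put
$$C=Q\times\Lambda\times\mathcal P,\qquad M=Z\times\{0\}\times\{0\}.$$
We construct $T$ on this set $C$ first.

### Step 3. Encoding and decoding paths

Define
$$I=\{(\gamma,\mu)\in\mathcal P\times\Lambda:\ \mu(0)>0,\ \ d(\gamma(t))\le\mu(t)\text{ for all }t\}.$$
Encode these pairs by the map
$$J:I\to C\setminus M,\qquad J(\gamma,\mu)=(\gamma(0),\ \mu,\ \mu(0)\gamma).$$
It satisfies
$$\operatorname{dist}(J(\gamma,\mu),M)=\mu(0).\tag{2}$$

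**Lemma 6.** There is a map $D:C\setminus M\to I$ with $DJ=\mathrm{id}$ and the following property. If $\xi=(x,\lambda,\eta)$ and $D\xi=(\gamma,\mu)$, then
$$\gamma(0)=x,\qquad\mu(0)\le\omega(\operatorname{dist}(\xi,M)).\tag{3}$$

*Proof.* Let $\pi:\mathcal H\to Q$ be the nearest-point retraction. Define successively
$$\begin{aligned}
s&=\operatorname{dist}(\xi,M)=\max\{d(x),\lambda(0),\|\eta\|\}\in(0,1],\\
\lambda_1(t)&=\max\{\lambda(t),se^{-t}\},\\
\gamma(t)&=c\Big(\pi\big(x+s^{-1}(\eta(t)-\eta(0))\big),\ \lambda_1(t)\Big),\\
u(t)&=\max\{\lambda_1(t),d(\gamma(t))\},\\
\mu&=\widehat u.
\end{aligned}$$
We have $0<\lambda_1(t)\le\lambda_1(0)=s$ and
$$u(t)\le\omega(\lambda_1(t)).\tag{4}$$
Thus $u\in C_0[0,\infty)$. By (1), $(\gamma,\mu)\in I$ and $\mu(0)\le\omega(s)$. Since $d(x)\le s$, we also have $\gamma(0)=c(x,s)=x$.

To check continuity, let $\xi_j\to\xi$ in $C\setminus M$. Then $s_j\to s>0$ and $\lambda_{1,j}\to\lambda_1$ uniformly. Hence $\gamma_j\to\gamma$ and $u_j\to u$ locally uniformly. By (4), the tails of the $u_j$ are uniformly small. So $u_j\to u$ uniformly, and $\mu_j\to\mu$ by (1).

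Finally, suppose $\xi=J(\gamma',\mu')$. Then $s=\mu'(0)$ and $\lambda_1=\mu'$. The argument of $\pi$ is $\gamma'(t)$, and neither $\pi$ nor $c$ moves it. Thus $\gamma=\gamma'$ and $\mu=\widehat{\mu'}=\mu'$. ∎

### Step 4. The map

The shifts
$$S_t(\gamma,\mu)=(\gamma(t+\cdot),\mu(t+\cdot)),\qquad t\ge0,$$
form a jointly continuous semiflow on $I$. Here $\mu(t)\ge e^{-t}\mu(0)>0$. The shifts commute with the action $h(\gamma,\mu)=(h\gamma,\mu)$.

Let $\delta(\gamma,\mu)>0$ be the unique solution of
$$\delta+\max_{0\le t\le\delta}|\gamma(t)-\gamma(0)|=\mu(0).\tag{5}$$
The left side is jointly continuous in $(\gamma,\delta)$ and strictly increasing in $\delta$. Hence $\delta$ is continuous on $I$. It is also $h$-invariant.

Define $\Theta:I\to I$ by $\Theta(y)=hS_{\delta(y)}y$, and put
$$T=J\Theta D\ \text{ on }C\setminus M,\qquad T(z,0,0)=(hz,0,0)\ \text{ on }M.$$

**Continuity.** Only points of $M$ need checking. Let $\xi=(x,\lambda,\eta)\notin M$ and $s=\operatorname{dist}(\xi,M)$. By (3) and (5), the first coordinate of $T\xi$ is within $\omega(s)$ of $hx$. The other two coordinates have norm at most $\omega(s)$. Thus $T\xi\to(hz,0,0)$ as $\xi\to(z,0,0)\in M$.

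**Attraction.** Let $\xi\notin M$ and $D\xi=y=(\gamma,\mu)$. Define $t_0=0$ and $t_{n+1}=t_n+\delta(S_{t_n}y)$. Since $DJ=\mathrm{id}$, equation (2) gives, for $n\ge1$,
$$T^n\xi=J(h^nS_{t_n}y),\qquad\operatorname{dist}(T^n\xi,M)=\mu(t_n).\tag{6}$$

Fix a compact set $K\subset C$ and $\varepsilon>0$. Choose $s_0>0$ with $\omega(s_0)<\varepsilon$. By (3) and (6), every point within $s_0$ of $M$ stays within $\varepsilon$ of $M$ forever.

It remains to treat the compact set $K'=\{\xi\in K:\operatorname{dist}(\xi,M)\ge s_0\}$. Its image $D(K')$ is compact. Compact subsets of $C_0[0,\infty)$ vanish uniformly at infinity, so there is $L$ with $\mu(L)<\varepsilon$ for all $(\gamma,\mu)\in D(K')$.

On the compact set $\{S_ty:0\le t\le L,\ y\in D(K')\}$, the function $\delta$ has a lower bound $\delta_0>0$. Hence $t_n\ge L$ whenever $n\ge L/\delta_0$. By (6), $T^n(K')$ is then within $\varepsilon$ of $M$. So $M$ is an attractor for compact sets.

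**No periodic points.** A periodic orbit is attracted to $M$, so it lies in $M$. This is impossible, because $h$ has no periodic point in $Z$.

This already disproves the attractor conjecture.

### Step 5. Arbitrary Banach spaces

We use three classical facts (see [1]):

- All separable infinite-dimensional Banach spaces are homeomorphic (Kadec).
- Each of them is homeomorphic to its closed unit ball (Klee, Bessaga–Klee).
- Convex subsets of Banach spaces are absolute retracts for metric spaces (Dugundji).

Let $E$ be an infinite-dimensional Banach space. Apply the first two facts to a separable infinite-dimensional closed subspace. They let us identify $C$ topologically with a closed subset of the unit ball of $E$. The third gives a retraction $r:E\to C$.

We have $(Tr)^n=T^nr$, and $r$ sends compact sets to compact sets. So $Tr$ has the required properties, both on $E$ and on its unit ball. ∎

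## 4. Proof of Theorem 2

Write $m=pq$ with $p,q>1$ coprime, and take $f,h,\Gamma$ from Section 2. The set $f(S^3)$ is compact and invariant, and it omits some point $v\in S^3$.

**Analytic maps.** Approximate $f$ uniformly by a polynomial map $\Psi:\mathbb R^4\to\mathbb R^4$. Its average $m^{-1}\sum_{g\in\Gamma}g^{-1}\Psi g$ is equivariant and approximates $f$ at least as well. Dividing by its norm gives a real-analytic equivariant map $f_1:S^3\to S^3$ that still omits $v$.

Let $\pi:S^3\setminus\{v\}\to\mathbb R^3$ be stereographic projection, scaled to send the compact invariant set $f_1(S^3)$ into the open unit ball. Put
$$F=\pi f_1\pi^{-1},\qquad G=\pi hf_1\pi^{-1}.$$
Both maps send $\mathbb R^3$ into the open unit ball. They commute because $f_1h=hf_1$, and $F^m=G^m$ because $h^m=\mathrm{id}$. A coincidence would give a fixed point of $h$ on $S^3$, so there is none.

For $n>3$, compose with the orthogonal projection onto $\mathbb R^3\subset\mathbb R^n$. More generally, a convex set of dimension at least three contains a copy of $B^3$ and retracts onto it, by Tietze's theorem. If $r$ is the retraction, then $Fr$ and $Gr$ commute and have no coincidence.

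**Polynomial maps.** Choose orthonormal coordinates $(x',x_4)\in\mathbb R^3\times\mathbb R$ with $v=(0,-1)$. Consider the polynomial automorphism
$$a(x',x_4)=(x',\ x_4+R|x'|^2).$$
The open sets $\{x_4+R|x'|^2>0\}$ increase with $R$ and cover $S^3\setminus\{v\}$. For large $R$, the compact set $a(f(S^3))$ therefore lies in the open upper half-space. It then lies in the interior of a closed round ball $K$ contained in that half-space.

The compact set $L=a^{-1}(K)$ omits $0$ and contains $f(S^3)$ in its interior. Approximate $x\mapsto f(x/|x|)$ on $\Gamma L$ by an equivariant polynomial map $\Phi$. For a sufficiently close approximation,
$$\Phi(L)\cup h\Phi(L)\subset\operatorname{int}L.$$
Put $F=a\Phi a^{-1}$ and $G=ah\Phi a^{-1}$. These polynomial maps commute, satisfy $F^m=G^m$, and send $K$ into its interior. They have no coincidence on $K$, because $h$ fixes only $0$ and $0\notin\Phi(L)$.

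An affine conjugation takes $K$ to $B^4$. Projection handles $n>4$.

**Polynomial automorphisms.** On $\mathbb R^4\times\mathbb R^4\times\mathbb R^{n-8}$ consider the Hénon-type map
$$H(x,y,u)=(\Phi(x)+\varepsilon y,\ \varepsilon x,\ \varepsilon u).$$
For $\varepsilon>0$ it is a polynomial automorphism commuting with $\tilde h=h\times h\times\mathrm{id}$.

Let $\tilde K\subset\mathbb R^n$ be the round ball with the same centre and radius as $K\times\{0\}$. Put $\tilde a=a\times\mathrm{id}$ and $\tilde L=\tilde a^{-1}(\tilde K)$. Then $\tilde L$ projects into $L$, and its interior contains $\operatorname{int}L\times\{0\}$.

For small $\varepsilon$, both $H$ and $\tilde hH$ therefore send $\tilde L$ into its interior. Their first components differ there, since $0\notin L$. Conjugating by $\tilde a$ and then by an affine map completes the proof. ∎

## 5. Proof of Theorem 3

Cohomology is Čech cohomology, with integer coefficients unless stated otherwise. We use the following classical results.

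- **Smith's theorem** [2, Ch. III, §7]. If a finite $p$-group acts on an $\mathbb F_p$-acyclic compact metric space, its fixed set is $\mathbb F_p$-acyclic. In particular, the fixed set is nonempty and connected.
- **Orbit spaces** [7, §1.12]. An open finite-to-one surjection between compact metric spaces preserves dimension. This applies to orbit maps of finite groups.
- **Hurewicz's theorem** [10]. On a compact metric space of dimension at most two, the maps to $\mathbb C$ with totally disconnected fibres are uniformly dense.

We also use additivity and multiplicativity of the local degree for maps of oriented surfaces [6, Ch. VIII, §4].

### Reduction to a group action

Let
$$X=\{y\in(B^n)^{\mathbb Z/m}:Gy_i=Fy_{i+1}\text{ for all }i\}.$$
The group $\Gamma=\mathbb Z/m$ acts on $X$ by cyclic shifts. A fixed point of this action gives a coincidence of $F$ and $G$.

Define $a:X\to B^n$ and $b:B^n\to X$ by
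$$a(y)=y_0,\qquad b(x)=(F^{m-i}G^ix)_{0\le i<m}.$$
The hypotheses ensure that $b(x)\in X$. On $X$ we have $G^iy_0=F^iy_i$. So $f=ba$ acts by $F^m$ in each coordinate and is equivariant.

Thus $\Gamma$ acts on $Z=\varprojlim(X,f)$, with equivariant projections $\pi_k:Z\to X$. It suffices to find a fixed point in $Z$.

The maps $a,b$ identify $Z$ with $\varprojlim(B^n,F^m)$. Hence $Z$ is acyclic with any coefficients, and $\dim Z\le n$. If $m$ is a prime power, Smith's theorem finishes the proof.

The case $n=1$ follows from $n=2$ by retraction, so assume $n=2$. Every closed subset of $Z$ is then an inverse limit of planar compacta, and has no cohomology in degrees at least two. In particular, a subcontinuum with $\check H^1=0$ is acyclic over $\mathbb Z$ and over every $\mathbb F_p$.

**Proposition 7.** If $P$ is a Sylow $p$-subgroup of $\Gamma$, with $p$ an odd prime dividing $m$, then $Z^P$ is acyclic.

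The proposition implies the theorem as follows. Suppose $Y\subset Z$ is an invariant acyclic continuum. By Smith's theorem, $Y\cap Z^P$ is a nonempty continuum. The exact sequence
$$\check H^1(Y)\oplus\check H^1(Z^P)\to\check H^1(Y\cap Z^P)\to\check H^2(Y\cup Z^P)=0$$
shows that it is acyclic. Inductively, the common fixed set of all odd Sylow subgroups is acyclic. The Sylow 2-subgroup has a fixed point in it, again by Smith's theorem.

### Proof of Proposition 7

The set $S=Z^P$ is a continuum. Let $\psi_0:S\to S^1$ be any map. We must show that it is null-homotopic. Let $\sigma$ generate $P$, and put $\zeta=e^{2\pi i/p}$.

**Step 1. An invariant function with labelled zeros.** Extend $\psi_0$ to a map $Z/P\to\mathbb C$, and approximate it using Hurewicz's theorem. This gives a $P$-invariant map $\psi:Z\to\mathbb C$, close to $\psi_0$ on $S$, whose zero set $E$ is totally disconnected and misses $S$.

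The stabilizer in $P$ of each point of $E$ lies in $\langle\sigma^p\rangle$. So each point has a clopen neighbourhood $V$ in $E$ with $V\cap\sigma^jV=\varnothing$ whenever $p\nmid j$. On $PV$, assign the value $\zeta^j$ to $\sigma^jV$. Take a finite cover of $E$ by such invariant clopen sets and make it disjoint. We obtain a map $\chi$ on $E$ with
$$\chi^p=1,\qquad\chi\sigma=\zeta\chi.$$
Extend $\chi$ to a map $Z\to\mathbb C$ and average so that the second identity holds everywhere. Then
$$\chi^p\notin(-\infty,0]\quad\text{wherever }\psi=0.\tag{7}$$

Condition (7) is stable under small uniform perturbations. By Stone–Weierstrass and averaging, we may assume that both functions factor through some $\pi_k$, with the same symmetries on $X$.

Condition (7) then holds on a neighbourhood of $\pi_k(Z)=\bigcap_jf^j(X)$. After composing with a power of $f$ and increasing $k$, it holds on all of $X$. From now on, $\psi$ and $\chi$ denote these functions on $X$.

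Choose $\varepsilon>0$ such that $\chi^p\notin(-\infty,0]$ wherever $|\psi|\le\varepsilon$. Replace $\psi$ by $\psi/\max\{\varepsilon,|\psi|\}$. Where $|\psi|<1$, the value of $\chi$ lies in one of $p$ disjoint open sectors. The index of that sector is a locally constant label
$$\ell:\{|\psi|<1\}\to\mathbb Z/p,\qquad\ell\sigma=\ell+1.$$
In particular, $|\psi|=1$ on $X^P$. Also $\psi\pi_k|S$ is homotopic to $\psi_0$.

**Step 2. Passing to the sphere.** Embed $B^2$ as a hemisphere of $S^2$, and extend $b$ over $S^2$ by a retraction. Put
$$A=a\pi_{k+2}(S),\qquad u_i=a\sigma^ib:S^2\to S^2\quad(0\le i<p).$$
The set $A$ is a continuum. Since $b(A)\subset X^P$, the maps $u_i$ agree on $A$. Equivariance of $f=ba$ gives
$$bu_i=\sigma^ibu_0.\tag{8}$$
Put $\varphi=\psi b$ and $g=\varphi u_0$. Then $g=\varphi u_i$ for every $i$. Also $|g|\le1$ everywhere and $|g|=1$ on $A$.

Since $ga\pi_{k+2}=\psi\pi_k$, it suffices to show that $g|A:A\to S^1$ is null-homotopic.

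Let $H_\pm$ be the open upper and lower half-planes, and let $y_\pm\in H_\pm$ be the purely imaginary points of modulus $1/4$.

**Step 3. For every component $W$ of $g^{-1}(H_\pm)\setminus A$, the degree $\deg(g,W,y_\pm)$ is divisible by $p$.**

Fix a sign and omit it from the notation. Let $\Omega$ be the component of $g^{-1}(H)$ containing $W$. The map $g:\Omega\to H$ is proper and not surjective, so its degree is zero. This proves the assertion if $\Omega\cap A=\varnothing$, since then $W=\Omega$.

Otherwise, all the sets $u_i(\Omega)$ lie in one component $\Omega'$ of $\varphi^{-1}(H)$. Define $v_i:\Omega\to\Omega'$ to equal $u_i$ on $W$ and $u_0$ elsewhere. It is continuous because the frontier of $W$ in $\Omega$ lies in $A$. It is proper because $\varphi v_i=g$. Let $d_i$ be its degree.

Split the fibre of $\varphi|\Omega'$ over $y$ into the disjoint compact sets
$$K_j=\{w\in\Omega':\varphi(w)=y,\ \ell(b(w))=j\},\qquad j\in\mathbb Z/p.$$
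Let $e_j$ be the contribution of $K_j$ to the degree of $\varphi$ at $y$. Let $c_j$ be the contribution of $W\cap u_0^{-1}(K_j)$ to the degree of $g$ at $y$.

By multiplicativity, $v_i^{-1}(K_j)$ contributes $d_ie_j$ to the degree of $g$. Outside $W$, this set does not depend on $i$. Inside $W$, it equals $W\cap u_0^{-1}(K_{j-i})$, by (8). Subtracting the case $i=0$ gives
$$c_{j-i}-c_j=(d_i-d_0)e_j.$$

Thus all cyclic shifts of the vector $(c_j)\in\mathbb R^p$ lie on one line. They have equal Euclidean norm, so at most two are distinct. Their number divides the odd prime $p$, so they are all equal. Therefore $\deg(g,W,y)=\sum_jc_j=pc_0$.

**Step 4. For every component $U$ of $S^2\setminus A$, we have $\deg(g,U,0)=0$.**

Since $A$ is a continuum, $U$ is an open disk. Only finitely many of the components $W\subset U$ from Step 3 meet $g^{-1}(y_\pm)$. In each of them, choose a compact connected set containing $W\cap g^{-1}(y_\pm)$. Choose a closed disk $\Delta\subset U$ whose interior contains these sets and the compact set $U\cap\{|g|\le1/2\}$.

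For a component $V$ of $\Delta\cap g^{-1}(H_\pm)$, put
$$\nu(V)=\deg(g,V\cap\operatorname{int}\Delta,y_\pm).$$
By the choice of $\Delta$, this is either zero or one of the degrees in Step 3. Hence $p\mid\nu(V)$.

Call a component of $\partial\Delta\setminus g^{-1}(\mathbb R)$ a *crossing* if it is an arc whose endpoints have images of opposite signs. There are finitely many crossings, by uniform continuity and because $|g|>1/2$ on $\partial\Delta$. Give a crossing the sign $+1$ if it runs from a positive value to a negative one, and $-1$ otherwise. These signs alternate around $\partial\Delta$.

Up to an overall sign, $\nu(V)$ is the sum of the signs of the crossings in $V$. To see this, replace $g$ by $\operatorname{Re}g$ on $\Delta\setminus V$. The new map is continuous, and $\nu(V)$ is the winding number of its boundary loop about $y_\pm$. The excursions of this loop from the real axis stay in $H_\pm\cap\{|z|>1/2\}$. Exactly the crossings contribute, each according to its direction.

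The sets $V$ are disjoint path-connected subsets of a disk. So they partition the crossings into blocks, no two of which interlace on $\partial\Delta$. A nonempty partition of this kind has a block of cyclically consecutive elements. The signed sum of that block is $0$ or $\pm1$. It is divisible by $p$, so it is zero.

Deleting this block preserves both alternation and non-interlacing. Induction gives $\nu(V)=0$ for every $V$. Consequently,
$$\deg(g,U,0)=\deg(g,\operatorname{int}\Delta,y_+)=\sum_{V\subset g^{-1}(H_+)}\nu(V)=0.$$

**Conclusion.** Only finitely many components $U$ contain zeros of $g$. By Step 4, we can redefine $g$ inside the corresponding disks $\Delta$ so that it has no zeros. Thus $g|A$ extends to a map $S^2\to\mathbb C\setminus\{0\}$ and is null-homotopic. This proves Proposition 7 and Theorem 3. ∎
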